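\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\newcommand{\cs}{\mathrm{C}^*}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inc}{\mathrm{inc}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}

\newcounter{claimcounter}
\newenvironment{claim}{\par\smallskip\noindent\refstepcounter{claimcounter}\underline{Claim \theclaimcounter:}}{\par}
\newenvironment{claimproof}{\par\smallskip\noindent\emph{Proof of Claim \theclaimcounter.}}{\par\smallskip}

\newtheoremstyle{smallcaps}{3pt}{3pt}{\itshape}{}{\scshape}{.}{.5em}{}
\theoremstyle{smallcaps}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

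\title{The Chern character classifies Rokhlin flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify Rokhlin actions of $\mathbb{R}^k$ on simple, separable, nuclear, $\mathcal{Z}$-stable, monotracial $\cs$-algebras that satisfy the UCT. The complete invariant for cocycle conjugacy is $K$-theory together with Connes' Chern character. In particular, a Rokhlin flow on an irrational rotation algebra is determined by its two rotation numbers, and the Razak--Jacelon algebra $\mathcal{W}$ carries exactly one Rokhlin action of $\mathbb{R}^k$ for every $k$.
\end{abstract}
\maketitle

\section{Introduction}

Absorption of the Jiang--Su algebra $\mathcal{Z}$ is the regularity condition under which simple, separable, nuclear $\cs$-algebras satisfying the UCT are determined by $K$-theory and traces (see \cite{CGSTW} and the references there). Jacelon and Winter \cite{JW} placed $\mathcal{Z}$ next to its stably projectionless relative $\mathcal{W}$. They also proposed a family $\mathcal{W}_n$ of monotracial algebras, to be compared with the crossed products of Cuntz algebras by flows studied in \cite{KK}. Questions about these algebras themselves, such as whether $\mathcal{W}\otimes\mathcal{W}\cong\mathcal{W}$, have since come within the reach of classification (see \cite{Na23}). Flows on such algebras are much less well understood, and they are the subject of this article.

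The natural flows to classify are those with Kishimoto's Rokhlin property \cite{Ki}. On the hyperfinite II$_1$ factor there is only one up to cocycle conjugacy \cite{MT}, and the same holds for actions of $\mathbb{R}^k$ \cite{Sh}. Szab\'o \cite{SzFlows} proved uniqueness on Kirchberg algebras (see \cite{GS2} for a far-reaching extension), and classified Rokhlin flows on $KK$-contractible algebras such as $\mathcal{W}$ by their effect on traces. In none of these results does $K$-theory distinguish between flows. It does so in the presence of an invariant trace and nontorsion $K$-theory: already the linear flows on an irrational rotation algebra are told apart by their rotation numbers. For recent work on discrete groups, see \cite{Discrete} and \cite{Na26}.

An action of $\mathbb{R}^k$ that preserves a trace on $A$ has a Chern character $K_*(A)\to\Lambda^*\mathbb{C}^k$, introduced by Connes \cite{Co80}. For $k=1$ it consists of the trace on $K_0$ and the rotation map on $K_1$. Theorem~\ref{main} says that this is a complete invariant for Rokhlin actions on monotracial classifiable $\cs$-algebras, unital or not. More precisely, an isomorphism of $K$-groups comes from a cocycle conjugacy if and only if it respects the Chern character and, where there is one, the class of the unit. To our knowledge, this is the first such classification in which the rotation map is allowed to be nonzero. Our proof does need the trace to be unique, and we do not determine the range of the invariant.

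We follow Schafhauser's strategy \cite{Sch20,CGSTW} of classifying maps modulo the trace-kernel ideal and then classifying their lifts. The last step of the proof is modelled on \cite{Sch24}. We also borrow the excision technique of Matui and Sato \cite{MS}, the use of quasicentral units in \cite{GS1}, and the intertwining arguments of \cite{Ga,SzSSA,SzCat}. Two further ideas make the strategy work for flows. First, averaging over Rokhlin towers embeds every equivariant bimodule into the trace-kernel ideal, which avoids estimating lengths of unitary paths. Second, both algebras embed equivariantly in a bundle of II$_1$ factors over a torus, whose $K$-theory is exactly what the Chern character sees.

Section~\ref{prelim} fixes notation and prepares the $KK$-theory. Section~\ref{lifts} classifies maps into the tracial quotient and their lifts (Theorem~\ref{lifting}). Section~\ref{classification} contains the classification (Theorem~\ref{main}) and its consequences for rotation algebras, $\mathcal{W}$ and $\mathcal{Z}$. Section~\ref{outlook} records what remains open.

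\section{Preliminaries} \label{prelim}

Throughout, $G=\mathbb{R}^k$. A \emph{$G$-algebra} is a $\cs$-algebra with a point-norm continuous action of $G$, usually written $t\cdot x$. We write $D^+$ for $D$ with a new unit adjoined, even if $D$ is unital. A \emph{morphism} $A\to D$ of $G$-algebras is a $^*$-homomorphism $\varphi$ together with a norm-continuous family of unitaries $u_t\in 1+D$ such that
\[
u_{s+t}=u_s(s\cdot u_t) \quad\text{and}\quad \varphi(t\cdot a)=u_t(t\cdot\varphi(a))u_t^*.
\]
The cocycle $u$ is usually suppressed, and equivariant maps are given the cocycle $1$. A unitary $z\in 1+D$ conjugates $(\varphi,u_t)$ to $(\Ad z\circ\varphi,\,zu_t(t\cdot z^*))$. Convergence of morphisms means pointwise convergence on $A$ and locally uniform convergence of the cocycles. A \emph{cocycle conjugacy} is an isomorphism that becomes equivariant after one of the actions is perturbed by a strictly continuous cocycle of multipliers.

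Put $\mathcal{S}(D)=\ell^\infty(D)/c_0(D)$. A bounded sequence $(x_n)$ is \emph{equicontinuous} if $\sup_n\|t\cdot x_n-x_n\|\to0$ as $t\to0$. Such sequences form a $G$-algebra $D_\infty\subset\mathcal{S}(D)$. Smoothing, that is, replacing $x_n$ by $\int f(t)\,t\cdot x_n\,dt$ with $f\in C_c(G)$, makes any bounded sequence equicontinuous. It follows that equicontinuous sequences lift along equivariant surjections. Identities in $D_\infty$ hold asymptotically for representing sequences, uniformly over translates by a compact set.

We call $B$ \emph{admissible} if it is simple, separable, nuclear and $\mathcal{Z}$-stable, with a unique tracial state $\tau$ and no unbounded traces. Its GNS closure is then the hyperfinite II$_1$ factor $\mathcal{R}$ \cite{Co76}. Moreover, $B$ has strict comparison with respect to $\tau$, and has stable rank one if it is unital \cite{Ro}. If $B$ is also a $G$-algebra, we let $J_B\subset B_\infty$ be the ideal of sequences that tend to zero in $2$-norm, and $q:B_\infty\to M_B:=B_\infty/J_B$ the quotient map.

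\begin{lemma} \label{reindex}
Let $B$ be an admissible $G$-algebra and $D\subset(B_\infty)_\infty$ a separable invariant $\cs$-subalgebra. There is an equivariant $^*$-homomorphism $D\to B_\infty$ that fixes $D\cap B_\infty$ and maps $D\cap(J_B)_\infty$ into $J_B$.
\end{lemma}

\begin{proof}
This is the usual reindexing. Take a countable dense $^*$-subalgebra over $\mathbb{Q}[i]$ that is invariant under $\mathbb{Q}^k$ and meets both intersections densely. Send its element $((x^{(j)}_n)_n)_j$ to $(x_n^{(j(n))})_n$. If $j(n)\to\infty$ slowly enough, this respects the algebraic operations, the norm and $2$-norm bounds, and the moduli of equicontinuity.
\end{proof}

Let $\mathbb{T}_T=G/T\mathbb{Z}^k$, and let $G$ act on $C(\mathbb{T}_T,B)$ by $(s\cdot f)(t)=s\cdot f(t-s)$. An action on a separable $\cs$-algebra $B$ has the \emph{Rokhlin property} if for every $T>0$ there is an equivariant $^*$-homomorphism
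\[
\Psi_T:C(\mathbb{T}_T,B)\to B_\infty
\]
that is the identity on $B$. This is equivalent to Kishimoto's condition that every character of $G$ has an eigenunitary in the continuous central sequence algebra, since finitely many eigenunitaries can be made to commute by passing to subsequences. The property survives cocycle perturbation and tensoring with arbitrary actions.

Suppose that $D$ is a $G$-algebra with an invariant bounded trace $\tau$, and let $\delta_1,\dots,\delta_k$ be the generators of the action. The \emph{Chern character} $\ch:K_*(D)\to\Lambda^*\mathbb{C}^k$ of \cite{Co80} has as its $(i_1<\dots<i_m)$-component the pairing of $K_m(D)$ with the cyclic cocycle
\[
(a_0,\dots,a_m)\mapsto\sum_{\sigma\in S_m}\mathrm{sgn}(\sigma)\,\tau\big(a_0\,\delta_{i_{\sigma(1)}}(a_1)\cdots\delta_{i_{\sigma(m)}}(a_m)\big)
\]
on the smooth elements. It is natural for equivariant trace-preserving maps. It is unchanged by cocycle perturbation, because an action and its perturbation are the two diagonal corners of one action on $M_2(D)$.

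All of our $KK$-classes are ordinary, nonequivariant ones. For separable $A$ and arbitrary $D$, the group $KK(A,D)$ means the inductive limit over separable subalgebras of $D$. It is half-exact in $D$ when $A$ is nuclear \cite{Sk}. Two $^*$-homomorphisms that agree modulo an ideal $J$ have a class $[\varphi,\psi]\in KK(A,J)$.

Let $A$ and $I$ be separable $G$-algebras, with $A$ nuclear. A \emph{representation} of $A$ on a countably generated Hilbert $I$-module $\E$ is a $^*$-homomorphism $A\to\mathcal{L}(\E)$ together with a compatible continuous action of $G$ on $\E$. Two representations form a \emph{Cuntz pair} if the $^*$-homomorphisms differ by compacts and the actions differ by a norm-continuous cocycle in $1+\K(\E)$.

Fix a faithful representation $\pi$ of $A^+$ on a Hilbert space $H$, obtained by summing the GNS representations of pure states $\omega_1,\omega_2,\dots$, each repeated infinitely often. By Kasparov's absorption theorem \cite{Ka80}, for every $^*$-homomorphism $\rho:A\to\mathcal{L}(\E)$ there are adjointable isometries $W_n:\E\to H\otimes I$ with
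\begin{equation} \label{kasparov}
\|W_n\rho(a)-\pi(a)W_n\|\to0\qquad(a\in A).
\end{equation}
We let $\sigma$ be the representation on $\mathcal{H}_I=L^2(G,H)\otimes I$ given by
\[
(\sigma(a)\xi)(s)=\pi((-s)\cdot a)\xi(s),\qquad(t\cdot\xi)(s)=t\cdot\xi(s-t).
\]
The following is a form of the stable uniqueness theorem of \cite{GS1}. The bound $m$ is what will allow us to lift the unitaries equicontinuously.

\begin{prop} \label{stable}
Let $A$ and $I$ be as above.
\begin{enumerate}[(i)]
\item Every element of $KK(A,I)$ is the class of a Cuntz pair of representations.
\item Suppose that $(\varphi,\psi)$ is a Cuntz pair on $\E$ with trivial class in $KK(A,I)$. Then there are $m\in\mathbb{N}$ and equicontinuous sequences $(d_{j,n})_n$, $1\le j\le m$, of self-adjoint elements of $\K(\E\oplus\mathcal{H}_I)$ such that
\[
\Ad z_n\circ(\varphi\oplus\sigma)\to\psi\oplus\sigma,\qquad\text{where } z_n=e^{id_{1,n}}\cdots e^{id_{m,n}}.
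\]
\end{enumerate}
\end{prop}

\begin{proof}
We use three known facts. Forgetting the action is an isomorphism $KK^G_*\to KK_*$, since $G$ is a contractible amenable Lie group \cite[Section 5]{Ka88}. Every class in $KK^G$ comes from a Cuntz pair \cite[Theorem 3.5]{Th}, which proves (i). Finally, a Kasparov cycle with trivial class in $KK^G$ becomes operator homotopic to a degenerate cycle once a degenerate cycle is added to it \cite[Remarque 5.11(2)]{BS}.

For (ii), regard $\varphi$ and $\psi$ as unital representations of $A^+$. With the identity as Fredholm operator they form a cycle whose class vanishes in $KK(A^+,I)$, and hence in $KK^G(A^+,I)$. Apply the third fact and compress by the unit of $A^+$. After adding a representation $\rho$, on a module $\F$, to both $\varphi$ and $\psi$, we obtain a norm-continuous path from $1$ to a unitary $U$ that conjugates $\varphi$ to $\psi$. The path consists of unitaries modulo $\K$ in the $\cs$-algebra
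\[
\mathcal{D}=\{x \mid [x,\varphi(A)]\subset\K,\ t\mapsto t\cdot x-x \text{ is norm-continuous into }\K\}.
\]
Hence $U=ze^{ih_1}\cdots e^{ih_m}$, with $h_j\in\mathcal{D}$ self-adjoint and $z\in1+\K$ unitary.

We may assume that $z=1$. Indeed, by the first fact there is an odd equivariant cycle $(\F',P)$ from $\mathbb{C}$ to $I$, with $P$ self-adjoint and a projection modulo compacts, such that $[e^{2\pi iP}]=-[z]$ in $K_1(I)$. Add $\F'$ and $\ell^2\otimes I$ to $\F$, letting $A$ act on them as zero. Then $P\in\mathcal{D}$, and $z\oplus e^{2\pi iP}\oplus1$ is a product of exponentials of compact operators. So $z\oplus 1\oplus 1$ is a product of exponentials from $\mathcal{D}$.

Let $(e_n)$ be an asymptotically invariant approximate unit of $\K$ that is quasicentral for $\varphi(A)$ and the $h_j$. Put $d_{j,n}=e_nh_je_n$. Then $h_j-d_{j,n}$ tends to zero strictly, is asymptotically invariant, and asymptotically commutes with $d_{j,n}$ and $\varphi(A)$. Thus $(d_{j,n})_n$ is equicontinuous, and $\Ad e^{id_{j,n}}\circ\chi\to\Ad e^{ih_j}\circ\chi$ whenever $\chi$ forms a Cuntz pair with $\varphi$. Applying this $m$ times proves (ii) with $\rho$ in place of $\sigma$.

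To pass to $\sigma$, take a unit vector $\zeta\in C_c(G)\subset L^2(G)$ and an isometry $W$ from the sequence (\ref{kasparov}) for $\rho$. Define an isometry $\tilde W:\F\to\mathcal{H}_I$ by
\[
(\tilde W\xi)(s)=\zeta(s)\,s\cdot W((-s)\cdot\xi).
\]
Choosing first $\zeta$ nearly translation invariant, and then $W$, we obtain isometries $\tilde W_n$ that asymptotically intertwine $\rho$ with $\sigma$, including the actions. Conjugate $d_{j,n}$, and therefore $z_n-1$, by $1\oplus\tilde W_n$. The convergence is preserved, because
\[
z_n\varphi(a)-\psi(a)z_n=(z_n-1)\varphi(a)-\psi(a)(z_n-1)+(\varphi(a)-\psi(a))
\]
and the last term is supported on $\E$. The same computation applies to the actions.
\end{proof}

\section{Tracial maps and their lifts} \label{lifts}

In this section, $B$ is an admissible $G$-algebra with the Rokhlin property. Let $D$ be a separable $G$-algebra with an invariant tracial state $\tau_D$ whose GNS closure is injective. An equivariant $^*$-homomorphism $\theta:D\to M_B$ is called \emph{tracial} if $\tau(\theta(d)_n)\to\tau_D(d)$ for all $d\in D$, where $(\theta(d)_n)_n$ is a representing sequence.

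\begin{lemma} \label{tracial}
Tracial maps $D\to M_B$ exist. If $\theta$ and $\theta'$ are two of them, then there is a self-adjoint $h\in B_\infty$ such that $q(h)$ is invariant, $\theta'=\Ad e^{iq(h)}\circ\theta$, and $q(h)$ commutes with $\theta(d)$ whenever $\theta(d)=\theta'(d)$.
\end{lemma}

\begin{proof}
Under $\Psi_T$, every limit trace pulls back to an invariant trace on $C(\mathbb{T}_T,B)$ that extends $\tau$. There is only one such trace, so $\Psi_T$ preserves traces and $2$-norms. Together with Kaplansky's density theorem, this gives a transfer principle. Suppose that finitely many elements of $L^\infty(\mathbb{T}_T,\mathcal{R})$ satisfy finitely many strict trace or $2$-norm inequalities. These may involve constants from $B$ and, uniformly over a compact subset of $G$, translates. Then some elements of $B$ satisfy the same inequalities, with the same norm bounds.

For existence, take a trace-preserving $^*$-homomorphism $\psi:D\to\mathcal{R}$, as provided by \cite{Co76}. The formula
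\[
\psi_T(d)(t)=t\cdot\psi((-t)\cdot d)\qquad(t\in[0,T)^k)
\]
defines a trace-preserving $^*$-homomorphism into $L^\infty(\mathbb{T}_T,\mathcal{R})$. The functions $s\cdot\psi_T(d)$ and $\psi_T(s\cdot d)$ agree off a set of measure $O(|s|/T)$. Transfer and a diagonal argument therefore give an equivariant trace-preserving $^*$-homomorphism $\theta$ from $D$ to the quotient of $\ell^\infty(B)$ by the $2$-norm null sequences, such that
\[
\limsup_n\sup_{|s|\le\delta}\|s\cdot\theta(d)_n-\theta(d)_n\|_2\le\sup_{|s|\le\delta}\|s\cdot d-d\|\qquad(\delta>0).
\]
Comparing Riemann sums shows that the smoothing of $(\theta(d)_n)_n$ by $f$ represents $\theta(\int f(s)\,s\cdot d\,ds)$. Hence $\theta$ takes values in $M_B$.

For uniqueness, hyperfiniteness gives unitaries $w_n\in\mathcal{R}$ that asymptotically conjugate $\theta$ to $\theta'$ in $2$-norm. Fix $T$, and define $z_n\in L^\infty(\mathbb{T}_T,\mathcal{R})$ by $z_n(t)=t\cdot w_n$ for $t\in[0,T)^k$. Since $\theta$ and $\theta'$ are equivariant and are represented by equicontinuous sequences, we have
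\[
\|z_n\theta(d)_nz_n^*-\theta'(d)_n\|_2\to0,\qquad\|s\cdot z_n-z_n\|_2^2=O(|s|/T).
\]

To take logarithms, divide the circle into $m$ equal arcs. Choose continuous functions $g_1,\dots,g_m$ with values in $[-2\pi,2\pi]$ such that $e^{ig_j(\lambda)}=\lambda$ off the $j$-th arc. For each $n$, some arc has spectral measure at most $1/m$ for $z_n$. For that arc, $h_n=g_j(z_n)$ satisfies $\|e^{ih_n}-z_n\|_2\le2m^{-1/2}$. Take $m$ large, then $T$, and then $n$. The element $h_n$ is then approximately invariant, and it approximately commutes with $\theta(d)_n$ whenever $\theta(d)=\theta'(d)$. Transfer to $B$ and diagonalize. The resulting sequence is asymptotically invariant in $2$-norm, locally uniformly on $G$. So it agrees with its smoothing by a probability density up to a $2$-norm null sequence, and this smoothing is the required $h$.
\end{proof}

Now let $A$ be a second admissible $G$-algebra, unital if and only if $B$ is, and fix a tracial map $\theta:A\to M_B$. Put $B^\sharp=B$ in the nonunital case. In the unital case put $B^\sharp=M_2(B)$, with $B$ as the top left corner. Write $Q=(B^\sharp)_\infty$ and $J=J_{B^\sharp}$, and regard $M_B$ as a subalgebra of $Q/J$. Extend the tracial state of $B^\sharp$ to a state $\tau$ on the unitization. In both cases,
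\begin{equation} \label{large}
\lim_n\tau(\theta^+(a)_n)>0\qquad\text{for every nonzero positive }a\in A^+.
\end{equation}
A \emph{lift} of $\theta$ is a morphism $(\varphi,u):A\to Q$ with $q\circ\varphi=\theta$ and $u_t\in1+J$.

Suppose that $E\subset Q$ is a separable invariant $\cs$-subalgebra with $q(E)=\theta(A)$. Put $I=E\cap J$, and write $x\mapsto\bar x$ for the quotient map $E^+\to A^+$. Given a representation of $A$ on a Hilbert $I$-module $\E$, let $E$ act diagonally on $I\oplus\E$, and set
\[
E[\E]=\{(x+c,\bar x)\mid x\in E,\ c\in\K(I\oplus\E)\}\subset\mathcal{L}(I\oplus\E)\oplus A.
\]
This $G$-algebra contains $E$ and is an extension of $A$ by $\K(I\oplus\E)$. The next lemma says that $Q$ already has room for it.

\begin{lemma} \label{absorb}
The inclusion $E\to Q$ extends to an equivariant $^*$-homomorphism $\Lambda:E[\E]\to Q$ that maps $\K(I\oplus\E)$ into $J$.
\end{lemma}

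\begin{proof}
We look for linear maps $V$ on $\E$ that satisfy
\begin{equation} \label{bimodule}
V(\xi)^*xV(\eta)=\langle\xi,\bar x\eta\rangle\qquad(x\in E^+,\ \xi,\eta\in\E).
\end{equation}
At first we ignore the action. Let $\mathcal{J}\subset\mathcal{S}(B^\sharp)$ be the ideal of all $2$-norm null sequences. By a diagonal argument, every separable subset of $\mathcal{J}$ has a unit among the positive contractions of $\mathcal{J}$.

\begin{claim} \label{plain}
For every separable $X\subset\mathcal{J}$ there is a linear map $V:\E\to\mathcal{J}$ that satisfies (\ref{bimodule}) and $XV(\E)=0$.
\end{claim}

\begin{claimproof}
We may assume that $I\subset X$. Let $e,d\in\mathcal{J}$ be positive contractions that are units for $I$ and $X$ respectively, and let $\omega$ be a pure state of $A^+$. We first find $v\in\mathcal{J}$ with
\begin{equation} \label{vector}
Xv=0\quad\text{and}\quad v^*xv=\omega(\bar x)e^2\quad(x\in E^+).
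\end{equation}
By a diagonal argument, it suffices to obtain the second identity up to $\epsilon$ on a finite set.

Excision \cite{AAP} gives a positive $a\in A^+$ of norm one with $\|a(\bar x-\omega(\bar x))a\|<\epsilon$ on that set. Lift $a$ to a positive contraction $\tilde a\in E^+$, and put $f=(1-d)\tilde a(1-d)$. Fix $\delta>0$. By (\ref{large}), the ranks $d_\tau((f_n-1+\delta)_+)$ are eventually bounded below, whereas $d_\tau((e_n^2-\delta)_+)\to0$. For large $n$, strict comparison therefore gives $v_n\in B^\sharp$ with
\[
v_n^*v_n=(e_n^2-2\delta)_+\quad\text{and}\quad\|f_nv_n-v_n\|\le\delta.
\]
Letting $\delta\to0$ slowly, we obtain $v$ with $v^*v=e^2$ and $fv=v$. The latter identity forces $dv=0$ and $\tilde av=v$, and so $Xv=0$. Since $\tilde a(x-\omega(\bar x))\tilde a$ is within $\epsilon$ of $I$, and $Iv=0$, we get $\|v^*xv-\omega(\bar x)e^2\|\le\epsilon$. This proves (\ref{vector}).

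Apply (\ref{vector}) to $\omega_1,\omega_2,\dots$ in turn, each time enlarging $X$ by $v_j^*E^+$ for the elements $v_j$ already found. If $\Omega_j\in H$ are the cyclic vectors, then $\pi(\bar x)\Omega_j\otimes b\mapsto xv_jb$ proves the claim for the module $H\otimes I$. The general case follows from (\ref{kasparov}) and another diagonal argument.
\end{claimproof}

\begin{claim}
There is an equivariant linear map $V:\E\to J$ that satisfies (\ref{bimodule}).
\end{claim}

\begin{claimproof}
Fix finite sets $\Xi\subset\E$ and $F\subset E^+$, a compact set $K\subset G$ and $\epsilon>0$. We show that for all large $n$ there are $v_n(\xi)\in B^\sharp$ with
\begin{equation} \label{coefficients}
\|v_n(\xi)^*x_n(s\cdot v_n(\eta))-\langle\xi,\bar x(s\cdot\eta)\rangle_n\|<\epsilon\qquad(\xi,\eta\in\Xi,\ x\in F,\ s\in K).
\end{equation}
Here the subscript $n$ refers to equicontinuous representatives, which we choose continuously over compact sets.

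Take finitely many nonnegative Lipschitz functions $\zeta_l$ on $\mathbb{T}_1$ with $\sum_l\zeta_l^2=1$, each supported in the interior of the image of a cube of side less than $1$. Rescale them to $\mathbb{T}_T$. For $t$ in the image of the $l$-th cube, let $t_l\in G$ be its lift to that cube. Choose $T$ so large that $K$-translates of the supports stay in these images, and that $\sum_l\zeta_l(t)\zeta_l(t-s)$ is uniformly close to $1$ for $s\in K$.

Using Claim~\ref{plain} repeatedly, choose maps $V_l$ that satisfy (\ref{bimodule}) and
\begin{equation} \label{colours}
V_l(\E)^*\,E^+\,(m\cdot V_{l'}(\E))=0\qquad(l\ne l',\ m\in T\mathbb{Z}^k).
\end{equation}
This is possible because only countably many translates occur. On the compact subset of $\E$ that occurs below, represent $V_l$ by maps $V_{l,n}$ into $B^\sharp$ that are continuous uniformly in $n$. Define $f_{\xi,n}\in C(\mathbb{T}_T,B^\sharp)$ by
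\[
f_{\xi,n}(t)=\sum_l\zeta_l(t)\,t_l\cdot V_{l,n}((-t_l)\cdot\xi).
\]
For $s\in K$ we have $(s\cdot f_{\eta,n})(t)=\sum_l\zeta_l(t-s)\,t_l\cdot V_{l,n}((s-t_l)\cdot\eta)$. Since $t_l-t_{l'}\in T\mathbb{Z}^k$, it follows from (\ref{bimodule}) and (\ref{colours}) that
\[
f_{\xi,n}(t)^*x_n(s\cdot f_{\eta,n})(t)-\sum_l\zeta_l(t)\zeta_l(t-s)\,\langle\xi,\bar x(s\cdot\eta)\rangle_n\to0
\]
as $n\to\infty$, uniformly in $t\in\mathbb{T}_T$ and $s\in K$. For each large $n$, we now obtain (\ref{coefficients}) by taking for $v_n(\xi)$ a sufficiently late term of a sequence that represents $\Psi_T(f_{\xi,n})$.

Diagonalize over increasing $\Xi$, $F$, $K$ and decreasing $\epsilon$. By (\ref{coefficients}) with $x=1$, the resulting sequences $v(\xi)$ are equicontinuous and lie in $J$. The same estimate shows that $\bar x(s\cdot\xi)\mapsto x(s\cdot v(\xi))$ preserves inner products. It therefore extends to the required map $V$.
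\end{claimproof}

By (\ref{bimodule}) we have $xV(\xi)=V(\bar x\xi)$, and in particular $IV(\E)=0$. So $\tilde V(b,\xi)=b+V(\xi)$ defines an equivariant, left $E$-linear map $I\oplus\E\to J$ that preserves inner products. Send the rank one operator $\xi\langle\eta,\cdot\rangle$ to $\tilde V(\xi)\tilde V(\eta)^*$. This defines an equivariant $^*$-homomorphism $\Lambda:\K(I\oplus\E)\to J$ that is the identity on $I$ and satisfies $\Lambda(xc)=x\Lambda(c)$ for $x\in E$. Finally, put $\Lambda(x+c,\bar x)=x+\Lambda(c)$.
\end{proof}

\begin{thm} \label{lifting}
The lifts of $\theta$ have the following properties.
\begin{enumerate}[(i)]
\item If $\varphi$ and $\psi$ are lifts with $[\varphi,\psi]=0$ in $KK(A,J)$, then they are conjugate by a unitary in $1+J$.
\item If $\varphi$ is a lift and $y\in KK(A,J)$, then there is a lift $\psi$ with $[\psi,\varphi]=y$.
\item Let $J\subset\mathcal{N}\subset Q$ be an invariant $\cs$-subalgebra with $\theta(A)\subset q(\mathcal{N})$. Let $y\in KK(A,\mathcal{N})$ satisfy $q_*y=[\theta]$ in $KK(A,q(\mathcal{N}))$. Then there is a lift $\varphi$ with $[\varphi]=y$.
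\end{enumerate}
\end{thm}

\begin{proof}
(i) Choose $E$ so that both morphisms take values in it and $[\varphi,\psi]=0$ in $KK(A,I)$. They form a Cuntz pair on the module $I$. Proposition~\ref{stable} says that, as morphisms into $E[\mathcal{H}_I]$, they are asymptotically conjugate by an equicontinuous sequence of unitaries $z_n\in1+\K(I\oplus\mathcal{H}_I)$. Then $(\Lambda(z_n))_n\in1+J_\infty$ conjugates $\varphi$ to $\psi$, and Lemma~\ref{reindex} moves this unitary into $1+J$.

(ii) Choose $E$ so that $\varphi$ takes values in it and $y$ comes from a Cuntz pair $(\rho_+,\rho_-)$ on a Hilbert $I$-module $\E$. Form $E[\E]$ using $\rho_-$. Then $\varphi\oplus\rho_+$ is a morphism into $E[\E]$, and $\psi=\Lambda\circ(\varphi\oplus\rho_+)$ is a lift. Since $\Lambda$ is the identity on the full corner $I$ of $\K(I\oplus\E)$, we have
\[
[\psi,\varphi]=\Lambda_*[\varphi\oplus\rho_+,\varphi\oplus\rho_-]=y.
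\]

(iii) It suffices to find one lift, since its class can then be corrected using half-exactness and (ii). Choose a separable invariant $S\subset\mathcal{N}$ such that $\bar S=q(S)$ contains $\theta(A)$, the class $y$ comes from a Cuntz pair $(\rho_+,\rho_-)$ on a Hilbert $S$-module $\F$, and $q_*y=[\theta]$ in $KK(A,\bar S)$. Put $E=S\cap q^{-1}(\theta(A))$ and $I=S\cap J$. Let $\mathcal{G}=S\oplus\F\oplus\mathcal{H}_S$, and use bars for the objects induced over $\bar S$.

The Cuntz pair $(0\oplus\bar\rho_+,\theta\oplus\bar\rho_-)$ has trivial class. Apply Proposition~\ref{stable}(ii) to it, and lift the $m$ equicontinuous self-adjoint sequences from $\K(\bar{\mathcal{G}})$ to $\K(\mathcal{G})$. Exponentiating gives an equicontinuous sequence of unitaries $z_n\in1+\K(\mathcal{G})$ such that the representations
\[
\Phi_n=\Ad z_n\circ(0\oplus\rho_+\oplus\sigma)\qquad\text{satisfy}\qquad\bar\Phi_n\to\theta\oplus\bar\rho_-\oplus\sigma.
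\]

Give $\mathcal{G}$ the action of $G$ that belongs to $\rho_-$, and let $x\in E$ act as $x\oplus\rho_-(\bar x)\oplus\sigma(\bar x)$. Let $U_n$ be the cocycle of $\Phi_n$ relative to this action. The sequences $\Phi_n(\bar x)-x$ and $U_n(t)-1$ are equicontinuous in $\K(\mathcal{G})$, and they tend to zero in $\K(\bar{\mathcal{G}})$. Up to null sequences, they therefore lie in $\K(\mathcal{G}I)$.

Write $\mathcal{G}I=I\oplus\E$. We have shown that $(\Phi_n)_n$ defines a morphism $A\to E[\E]_\infty$. Composing with $\Lambda$ gives a morphism $\varphi':A\to Q_\infty$ with $\varphi'(\bar x)-x\in J_\infty$ for $x\in E$ and with cocycle in $1+J_\infty$. Lemma~\ref{reindex} turns $\varphi'$ into a lift.
\end{proof}

\section{Classification by the Chern character} \label{classification}

To apply Theorem~\ref{lifting}(iii), we must turn an equality of Chern characters into an equality of $KK$-classes. The following algebra does this.

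\begin{prop} \label{torus}
Let $A$ and $B$ be admissible $G$-algebras. There are a separable $G$-algebra $N$ with a faithful invariant tracial state, and equivariant trace-preserving embeddings $i_A:A\to N$ and $i_B:B\to N$, such that:
\begin{enumerate}[(i)]
\item the GNS closure of $N$ is injective;
\item $K_*(N)$ is divisible, and $\ch$ is injective on $K_*(N)$.
\end{enumerate}
\end{prop}

\begin{proof}
The crossed product $(A^+\otimes B^+)\rtimes\mathbb{Z}^k$ by the lattice $\mathbb{Z}^k\subset G$ is nuclear and has a canonical tracial state. It therefore has a unital trace-preserving $^*$-homomorphism $\rho$ into $\mathcal{R}$. Write the images of the implementing unitaries as $e^{i\langle m,h\rangle}$ for $m\in\mathbb{Z}^k$, where $h_1,\dots,h_k\in\mathcal{R}$ are commuting self-adjoint elements. Consider
\[
N'=\{f\in C_b(G,\mathcal{R})\mid f(t+m)=e^{-i\langle m,h\rangle}f(t)e^{i\langle m,h\rangle}\text{ for }m\in\mathbb{Z}^k\},
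\]
with the action $(s\cdot f)(t)=f(t-s)$ and the trace given by integration over $[0,1)^k$. The formula $i_A(a)(t)=\rho((-t)\cdot a)$ defines an equivariant trace-preserving embedding, and $i_B$ is defined in the same way.

Pointwise conjugation by $e^{i\langle t,h\rangle}$ identifies $N'$ with $C(\mathbb{T}_1,\mathcal{R})$. It turns the action into a cocycle perturbation of translation. Since $K_0(\mathcal{R})=\mathbb{R}$ and $K_1(\mathcal{R})=0$, we have $K_*(N')=K^*(\mathbb{T}_1)\otimes\mathbb{R}$. On this group $\ch$ is, up to a nonzero constant in each degree, the ordinary Chern character of the torus. It is therefore injective.

Finally, start from $\cs(i_A(A),i_B(B))$ and enlarge it countably many times. At each step, adjoin countably many elements and their translates, so as to divide all current $K$-classes by all positive integers and to kill those that vanish in $N'$. The closed union $N$ is separable and invariant, and $K_*(N)$ is a divisible subgroup of $K_*(N')$. Its GNS closure lies in $L^\infty(\mathbb{T}_1,\mathcal{R})$, so it is injective.
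\end{proof}

\begin{thm} \label{main}
Let $A$ and $B$ be simple, separable, nuclear, $\mathcal{Z}$-stable $\cs$-algebras that satisfy the UCT, each with a unique tracial state and no unbounded traces. Suppose that both are unital or both are nonunital. Let $\alpha$ and $\beta$ be actions of $\mathbb{R}^k$ on $A$ and $B$ with the Rokhlin property. Then a graded isomorphism $\kappa_*:K_*(A)\to K_*(B)$ is induced by a cocycle conjugacy if and only if
\[
\ch_\beta\circ\kappa_*=\ch_\alpha
\]
and, in the unital case, $\kappa_*[1_A]=[1_B]$.
\end{thm}

\begin{proof}
The conditions are necessary by the invariance of $\ch$. Suppose that they hold, and use the UCT to lift $\kappa_*$ to $\kappa\in KK(A,B)$. We write $\inc$ for inclusions by constant sequences. We first realize $\kappa_*$ by an embedding, and then correct the embedding to an isomorphism.

\begin{claim} \label{embedding}
There is a trace-preserving morphism $\iota:A\to B$ that induces $\kappa_*$.
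\end{claim}

\begin{claimproof}
Take $N$ from Proposition~\ref{torus}. The maps $(i_B)_*\circ\kappa_*$ and $(i_A)_*$ have the same Chern character, so they are equal. Since $K_*(N)$ is divisible, the UCT gives
\begin{equation} \label{agree}
[i_B]\circ\kappa=[i_A]\quad\text{in }KK(A,N).
\end{equation}
Lemma~\ref{tracial} provides a tracial map $\nu:N\to M_B$. By its uniqueness statement, we may assume that $\nu\circ i_B=q|_B$. Put $\theta=\nu\circ i_A$ and $\mathcal{N}=q^{-1}(\nu(N))\subset Q$, and note that $B\subset\mathcal{N}$. By (\ref{agree}) and Theorem~\ref{lifting}(iii), $\theta$ has a lift $\varphi$ with
\begin{equation} \label{class}
[\varphi]=[\inc]\circ\kappa\quad\text{in }KK(A,\mathcal{N}).
\end{equation}

Let $r:\mathbb{N}\to\mathbb{N}$ tend to infinity, and let $r^*$ be the endomorphism $(x_n)\mapsto(x_{r(n)})$ of $Q$ and of $M_B$. We show that $r^*\circ\varphi$ is conjugate to $\varphi$. The tracial maps $\nu$ and $r^*\circ\nu$ agree on $i_B(B)$. So Lemma~\ref{tracial} gives a self-adjoint $h\in B_\infty$ such that $q(h)$ is invariant, commutes with $q(B)$, and satisfies $r^*\circ\nu=\Ad e^{iq(h)}\circ\nu$.

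The endomorphism $f=\Ad e^{-ih}\circ r^*$ of $\mathcal{N}$ agrees with the identity modulo $J$. With the cocycle obtained by conjugation, $f\circ\varphi$ is again a lift of $\theta$. For $0\le s\le1$, the map $\Ad e^{-ish}\circ\inc$ agrees with $\inc$ on $B$ modulo $J$, and hence $[f\circ\inc,\inc]=0$ in $KK(B,J)$. Computing in a separable subalgebra of $\mathcal{N}$ where (\ref{class}) holds, we find
\[
[f\circ\varphi,\varphi]=[f,\id]\circ[\varphi]=[f\circ\inc,\inc]\circ\kappa=0.
\]
By Theorem~\ref{lifting}(i), $f\circ\varphi$ is conjugate to $\varphi$, and therefore so is $r^*\circ\varphi$.

We now use the reparametrization argument of \cite{Ga,SzCat}. Represent $\varphi$ by maps $\varphi_n:A\to B^\sharp$, and its cocycle by an equicontinuous family of maps $u_n:G\to1+B^\sharp$. Fix a finite subset of $A$, a compact subset of $G$ and $\epsilon>0$. For all sufficiently large $m$ and $n$, some unitary conjugates $(\varphi_n,u_n)$ to within $\epsilon$ of $(\varphi_m,u_m)$ on these sets. Otherwise, the offending indices would give two reparametrizations of $\varphi$ that are not conjugate. We can therefore choose $n_1<n_2<\cdots$ and unitaries $w_j$ such that the conjugates of $(\varphi_{n_j},u_{n_j})$ by $w_1\cdots w_j$ form a Cauchy sequence.

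The limit is a morphism $\iota:A\to B^\sharp$. In $\mathcal{S}(B^\sharp)$ it is unitarily equivalent to a reparametrization of $\varphi$. Since $K_*(B^\sharp)\to K_*(\mathcal{S}(B^\sharp))$ is injective, (\ref{class}) shows that $\iota$ induces $\kappa_*$. In the nonunital case $\iota$ preserves the trace because $\theta$ is tracial, and we are done. In the unital case $[\iota(1_A)]=[1_B]$, so by stable rank one we may conjugate $\iota$ to arrange that $\iota(1_A)=1_B\in M_2(B)$. The cocycle then commutes with $1_B$, and we compress by this projection.
\end{claimproof}

After perturbing $\beta$ by the cocycle of $\iota$, we may assume that $\iota$ is equivariant. It is a $KK$-equivalence by the UCT. It induces an equivariant map $\iota_\infty:(A^\sharp)_\infty\to(B^\sharp)_\infty$ that respects the trace-kernel ideals.

\begin{claim} \label{unitary}
There is an invariant unitary $z\in1+(B^\sharp)_\infty$ that commutes with $\iota(A)$ and satisfies $z^*Bz\subset\iota_\infty(A_\infty)$.
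\end{claim}

\begin{claimproof}
We apply Section~\ref{lifts} with the roles of $A$ and $B$ exchanged. By Lemma~\ref{tracial}, there is a tracial map $\theta':B\to M_A$ with $\theta'\circ\iota=q|_A$. Then $[\theta']=q_*([\inc]\circ[\iota]^{-1})$, so $\theta'$ has a lift $\chi$ by Theorem~\ref{lifting}(iii).

Composition with $[\iota]$ is a bijection from $KK(B,J_{A^\sharp})$ to $KK(A,J_{A^\sharp})$. By Theorem~\ref{lifting}(ii), we may therefore choose $\chi$ so that $[\chi\circ\iota,\inc]=0$. By Theorem~\ref{lifting}(i), we may then conjugate $\chi$ so that $\chi\circ\iota=\inc$ as morphisms. In particular, the cocycle of $\chi$ is trivial. Also $\chi(B)\subset A_\infty$, since $\chi(1_B)=1_A$ in the unital case.

The tracial maps $q\circ\iota_\infty\circ\chi$ and $q|_B$ from $B$ to $M_B$ agree on $\iota(A)$. Take $h$ from Lemma~\ref{tracial}, so that $\psi=\Ad e^{ih}\circ\iota_\infty\circ\chi$ is a lift of $q|_B$ and $q(h)$ commutes with $q(\iota(A))$. Shrinking $h$ to zero shows that
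\[
[\psi,\inc]\circ[\iota]=[\Ad e^{ih}\circ\iota,\iota]=0.
\]
Thus $[\psi,\inc]=0$, and by Theorem~\ref{lifting}(i) some unitary $z$ conjugates $\iota_\infty\circ\chi$ to $\inc$. Both of these morphisms have trivial cocycle, so $z$ is invariant. They agree on $\iota(A)$, so $z$ commutes with $\iota(A)$. Finally, $z^*bz=\iota_\infty(\chi(b))$ for $b\in B$.
\end{claimproof}

We finish with one-sided intertwining \cite[Lemma 2.1]{SzSSA}. Let $\iota':A'\to B'$ be a unital equivariant embedding of separable $G$-algebras. Suppose that there is an invariant unitary $z\in B'_\infty$ that commutes with $\iota'(A')$ and satisfies $z^*B'z\subset\iota'_\infty(A'_\infty)$. That lemma says that $\iota'$ is then approximately unitarily equivalent to a cocycle conjugacy.

In the unital case we apply this to $\iota$, after compressing the unitary of Claim~\ref{unitary} by $1_B$. In the nonunital case we apply it to $\iota^+:A^+\to B^+$, and the resulting isomorphism restricts to one from $A$ onto $B$. In both cases we obtain a cocycle conjugacy that induces $\iota_*=\kappa_*$.
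\end{proof}

Let $A_\vartheta=\cs(u_1,u_2)$ be an irrational rotation algebra. A flow with generator $\delta$ has a rotation map, which sends the class of a smooth unitary $w$ to $\frac{1}{2\pi i}\tau(w^*\delta(w))$. Its values on $[u_1]$ and $[u_2]$ form the \emph{rotation vector} $(p_1,p_2)\in\mathbb{R}^2$ of the flow.

\begin{corollary} \label{rotation}
Two Rokhlin flows on $A_\vartheta$ are cocycle conjugate if and only if their rotation vectors lie in the same $GL_2(\mathbb{Z})$-orbit. If $p_2\ne0$ and $p_1/p_2\notin\mathbb{Q}(\vartheta)$, then every Rokhlin flow with rotation vector $(p_1,p_2)$ is cocycle conjugate to the linear flow $t\cdot u_j=e^{2\pi ip_jt}u_j$.
\end{corollary}

\begin{proof}
The trace is injective on $K_0(A_\vartheta)$, and $K_1(A_\vartheta)=\mathbb{Z}^2$. So the first statement is Theorem~\ref{main}. For the second, it remains to recall why the linear flow has the Rokhlin property (cf.\ \cite{Ki}). The hypothesis implies that the map
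\[
(m_1,m_2)\mapsto(m_1\vartheta,\,m_2\vartheta,\,m_1p_1+m_2p_2)
\]
has dense range in $(\mathbb{R}/\mathbb{Z})^2\times\mathbb{R}$. The monomials $u_1^{m_1}u_2^{m_2}$ therefore supply central sequences of eigenunitaries with any prescribed limiting frequency.
\end{proof}

The algebras $\mathcal{W}_n$ proposed in \cite{JW} have $K$-theory $(0,\mathbb{Z}/(n-1)\mathbb{Z})$, so their $\mathcal{Z}$-stable UCT models are covered by part (i) below. For $\mathcal{W}$ and $k=1$, this part is due to Szab\'o \cite{SzFlows}.

\begin{corollary}
Let $A$ be admissible and satisfy the UCT.
\begin{enumerate}[(i)]
\item If $K_*(A)$ is torsion, then $A$ has at most one Rokhlin action of $\mathbb{R}^k$ up to cocycle conjugacy. The algebra $\mathcal{W}$ has exactly one.
\item Every Rokhlin action $\alpha$ of $\mathbb{R}^k$ on $A$ is cocycle conjugate to $\alpha\otimes\gamma$, for every action $\gamma$ of $\mathbb{R}^k$ on $\mathcal{Z}$.
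\end{enumerate}
\end{corollary}

\begin{proof}
In (i) the Chern character vanishes. For existence, take the product of $k$ linear Rokhlin flows on $A_\vartheta^{\otimes k}$, and use that $\mathcal{W}\otimes A_\vartheta^{\otimes k}\cong\mathcal{W}$ \cite{Na23}. In (ii), the first factor embedding $A\to A\otimes\mathcal{Z}$ is equivariant and trace-preserving, and it is an isomorphism on $K$-theory.
\end{proof}

\section{Outlook} \label{outlook}

\subsection{} It would be desirable to remove the assumption of a unique trace. Proposition~\ref{torus} makes a lattice act by inner automorphisms, so it cannot be used as it stands when the action moves traces. For flows, the rotation map should then take values in $H^1(\mathbb{R},\mathrm{Aff}\,T(A))$. We do not know whether this map, the flow on $T(A)$ and the Elliott invariant form a complete invariant.

\subsection{} Which Chern characters occur? For a Rokhlin flow on a unital admissible algebra, the eigenunitaries force the rotation map to have dense range. In particular, $\mathcal{Z}$ itself has no Rokhlin flow. It is natural to ask whether density is the only restriction, and what replaces it for $k\ge2$. Eigenunitaries impose no evident restriction in the stably projectionless case. We expect every $\mathcal{W}_n$ to carry a Rokhlin action of $\mathbb{R}^k$, but have not proved this.

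\end{document}
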